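\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\def\bC{\mathbb C}
\def\bD{\mathbb D}
\def\bR{\mathbb R}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\fa{\mathfrak a}
\def\fg{\mathfrak g}
\def\fm{\mathfrak m}
\def\al{\alpha}
\def\ph{\varphi}
\def\del{\delta}
\def\de{\partial}
\def\lan{\langle}
\def\ran{\rangle}
\def\inv{^{-1}}
\def\SL{{\rm SL}}
\def\quo{/\!\!/}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Differential operators on rings of invariants]
{A Hadamard formula for invariants\\ and the Levasseur--Stafford conjecture\\ for self-dual representations}
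\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Levasseur and Stafford conjectured that the differential operators on the ring of invariants $\bC[V]^G$ of a reductive group form a simple ring. We prove this for every self-dual representation $V$. This settles the conjecture for orbit spaces of compact linear groups, for invariants of tuples of matrices, and for all representations of semisimple groups whose Weyl group contains $-1$. We also prove it for the representations that satisfy an inequality between weights and roots. For each simple group this leaves out only finitely many representations, up to trivial summands.

The main step is a Hadamard-type formula, which recovers every invariant from invariants vanishing on a given hypersurface.
\end{abstract}

\maketitle

\tableofcontents

\section{Formulation of the problem and plan of the proof}\label{sec_intro}

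Let $G$ be a complex reductive group, not necessarily connected, with identity component $G^0$ and Lie algebra $\fg$. Let $V$ be a finite dimensional rational representation of $G$, and set
$$
R=\bC[V]^G\ .
$$
We write $\bD(R)$ for the ring of differential operators on $R$, in the sense of Grothendieck. For an affine variety $Z$ we abbreviate $\bD(\bC[Z])$ to $\bD(Z)$. Each element of $\bD(V)^G$ restricts to an element of $\bD(R)$, but in general not all of $\bD(R)$ arises in this way.

The following problem goes back to Levasseur and Stafford \cite{LS}; see also \cite{SVdB,VdB}.
\medskip

\noindent{\bf Conjecture.} {\it The ring $\bD(R)$ is simple.}
\medskip

This is clear if $R$ is a polynomial ring. It is known for finite groups \cite{Le}, for tori and their finite extensions \cite{MVdB}, for the classical rings of invariants of the general linear, orthogonal and symplectic groups \cite{LS}, and for some representations of $\SL_2$ \cite{VdB}. Smith and Van den Bergh \cite{SVdB} proved the analogue for linearly reductive groups in positive characteristic, where $G^0$ is necessarily a torus. Schwarz \cite{S2} showed that $\bD(V)^G\to\bD(R)$ is onto when $V$ is sufficiently large. For polar representations, the image of this map is studied in \cite{BLNS}, and it need not be simple. To our knowledge, there was no connected nonabelian group for which the conjecture had been proved for all representations.

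We fix a maximal compact subgroup $K$ of $G$ and a $K$-invariant hermitian product on $V$. Let $T$ be the complexification of a maximal torus of $K$, and $\fa\subset\fg$ the real span of the cocharacters of $T$. For $b\in\fa$ and a $G$-module $U$, we denote by $U^b$ the kernel of $b$ in $U$, and by $\rho_U(b)$ the sum of its positive eigenvalues, with multiplicities. We set
$$
\del(b)=\rho_V(b)-\rho_\fg(b)\ .
$$

\begin{theorem}\label{main}
The ring $\bD(\bC[V]^G)$ is simple in each of the following cases:
\begin{enumerate}
\item[\rm(a)] $V$ is equivalent to $V^*$ as a representation of $G^0$;
\item[\rm(b)] $\del(b)>0$ for every nonzero $b\in\fa$.
\end{enumerate}
In case {\rm(b)} the image of $\bD(V)^G$ in $\bD(\bC[V]^G)$ is simple too.
\end{theorem}

In (a) nothing is assumed on the size of $V$ or on its stabilisers.

\begin{corollary}\label{cases}
The conjecture holds in all the cases of Table \ref{table}.
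\end{corollary}

\begin{table}[ht]
\begin{center}
\begin{tabular}{|r||p{5.4cm}|p{5.6cm}|}
\hline
&$G$&$V$\\
\hline\hline
1&semisimple, with simple factors of types $A_1$, $B_n$, $C_n$, $D_{2n}$, $G_2$, $F_4$, $E_7$, $E_8$&arbitrary\\
\hline
2&reductive&the complexification of a real representation of $K$, e.g. $\fg^{\oplus m}$\\
\hline
3&semisimple&$\codim V^{\fg_i}>2(\dim G)^2$ for each simple ideal $\fg_i$ of $\fg$\\
\hline
4&$\SL_n$&$S^d\bC^n$, for all $n$ and $d$\\
\hline
\end{tabular}
\end{center}
\bigskip
\caption{}\label{table}
\end{table}

Line 2 contains the invariants of $m$ matrices of any size under simultaneous conjugation. By line 3, a simple group has at most finitely many representations with $V^\fg=0$ for which the conjecture is undecided.

The conjecture is also posed for nonlinear actions \cite{VdB}, and there we obtain the following.

\begin{corollary}\label{varieties}
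Let $G$ act on a smooth connected affine variety $X$. Assume that $T_xX$ is a self-dual representation of $G_x^0$ whenever the orbit $Gx$ is closed. Then $\bD(X\quo G)$ is simple.
\end{corollary}

For $G$ connected, this applies to the character varieties $G^m\quo G$ of free groups and to the varieties of double cosets of two reductive subgroups.

We do not prove the conjecture in full generality. For instance, neither hypothesis of Theorem \ref{main} holds for $\SL_n$ acting on $p$ vectors and $q$ covectors, with $p>n$ and $p+q\le 2n-2$.
\medskip

Let us explain what has to be proved. Taking repeated commutators with elements of $R$, one sees that every nonzero two-sided ideal of $\bD(R)$ contains a nonzero $f\in R$. So one would like to find $P_j,Q_j\in\bD(V)^G$ with
\begin{equation}\label{hadamard0}
\ph=\sum_jP_j(f\,Q_j\ph)\ ,\qquad(\ph\in R)\ .
\end{equation}
This is a formula of Hadamard type. It writes any invariant as a sum of invariant derivatives of invariants vanishing on $f=0$. It can fail (see Remark \ref{needh}), and what we prove is a weighted version of it.

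\begin{proposition}\label{hadamard}
Assume that $\del\ge0$ on $\fa$. Let $h\in R$ be nonzero and homogeneous, and such that
\begin{equation}\label{admissible}
h_{|_{V^b}}=0\quad\text{ whenever }b\ne0\text{ and }\del(b)=0\ .
\end{equation}
Then for every nonzero $f\in R$ there are finitely many $P_j,Q_j\in\bD(V)^G$ such that
\begin{equation}\label{hadamard1}
h\ph=\sum_jP_j(fh\,Q_j\ph)\ ,\qquad(\ph\in R)\ .
\end{equation}
\end{proposition}

In case (b) of Theorem \ref{main} we can take $h=1$. In case (a) we will construct an $h$ for which the operators $hQ_jh\inv$ still preserve $R$, although they need not come from $\bD(V)^G$.

The proof of Proposition \ref{hadamard} has a formal resemblance to that of the generalised Hadamard lemma of Fischer, Ricci and Yakimova \cite{FRY}. In order to divide by an equivariant operator $M_m$, they compose it with a second operator so as to obtain a scalar polynomial $u_m$ in the spectral variables. They then locate the zeros of $u_m$, and divide by $u_m$ instead \cite[Proposition 4.3 and Section 5]{FRY}. A scalar appears there because their invariant operators commute, which is not the case in $\bD(V)^G$. We make up for this by using the order of vanishing $s$ along $f=0$ as the spectral variable, and by acting on both sides of the averaging operator
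$$
E\psi(x)=\int_K\psi(kx)\,dk\ .
$$
With multiplication by $f$ in the place of $M_m$, we arrive at an identity
\begin{equation}\label{functional}
\sum_jP_j(s)\circ hf^{s+1}E\circ Q_j=u(s)\,hf^sE\ ,
\end{equation}
where $u$ is a polynomial. The point is to show that $u(0)\ne0$.

For this we adapt Kashiwara's proof that the roots of Bernstein polynomials are negative \cite{Ka}, in the form with top-degree forms used by Lichtin \cite{Li}. What makes it work is that the holomorphic form representing $hE$ is square integrable. A general relation between square integrability and minimal extensions of $\cD$-modules is due to Barlet and Kashiwara \cite{BaKa}. The functions $\rho_U$, and their use in volume estimates, come from Benoist and Kobayashi \cite{BK1}, who relate them to generic stabilisers in \cite{BK3}. For $G\subset\SL(V)$, condition (b) is the one that defines ``good or ugly'' gauge theories, cf. \cite{GW}.
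\medskip

Section \ref{sec_L2} contains the integrability estimate, and Section \ref{sec_division} the proof of Proposition \ref{hadamard}. In Section \ref{sec_slices} we prove that $\del\ge0$ for a self-dual representation with a stable point, and that all cases of equality are caused by one slice representation of $\SL_2$. In Section \ref{sec_taylor} we construct $h$, and study it by a Taylor expansion at the points having that slice. Theorem \ref{main} and its corollaries are proved in Section \ref{sec_conclusion}.

\section{Square integrability of the averaging kernel}\label{sec_L2}

Let $dg$ be a nonzero left-invariant holomorphic form of top degree on $G$, and $dx$ a nonzero constant one on $V$. The associated measures $|dg|^2$ and $|dx|^2$ are Haar measures.

\begin{lemma}\label{L2}
Under the hypotheses of Proposition \ref{hadamard}, the form
$$
\omega=h(x)\,dg\wedge dx
$$
is square integrable on $\{(g,x)\in G\times V:|x|\le r,\ |gx|\le r\}$, for every $r>0$.
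\end{lemma}

\begin{proof}
Since $h$ is homogeneous, we may take $r=1$. In the decomposition $G=K\exp(\fa)K$, the Haar measure has density
$$
c\prod_{\al>0}\sinh^2\al(b)\le Ce^{2\rho_\fg(b)}\ ,
$$
where $\al$ runs over the positive roots. By $K$-invariance, it is enough to prove that
\begin{equation}\label{integral}
\int_\fa e^{2\rho_\fg(b)}\int_{|x|\le1,\ |e^bx|\le1}|h(x)|^2\,|dx|^2\,db<\infty\ .
\end{equation}

Let $x_i$ be the coordinates in an orthonormal basis of weight vectors, of weights $\nu_i$. The inner domain of integration lies in the polydisc $|x_i|\le e^{-\nu_i(b)_+}$, whose volume is a constant times $e^{-2\rho_V(b)}$. On this polydisc $|h|\le Ce^{-\gamma(b)}$, where
$$
\gamma(b)=\min\Big\{\sum_im_i\,\nu_i(b)_+\ :\ \text{the monomial $x^m$ occurs in $h$}\Big\}\ge0\ .
$$

Suppose that $b\ne0$ and $\del(b)=0$. By \eqref{admissible}, every monomial of $h$ contains a variable with $\nu_i(b)\ne0$. Being $T$-invariant, it also contains one with $\nu_i(b)>0$. Thus $\gamma(b)>0$.

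It follows that the continuous, positively homogeneous function $\del+\gamma$ is positive away from $0$. So $\del(b)+\gamma(b)\ge c|b|$ with $c>0$, and \eqref{integral} is at most $C\int_\fa e^{-2c|b|}\,db$.
\end{proof}

\section{Proof of Proposition \ref{hadamard}}\label{sec_division}

We fix $h$ and $f$ as in the statement. For the basic facts on algebraic $\cD$-modules we refer to \cite{HTT}.

\subsection{A module of kernels}

Let $Y=V\times V$, with variables $(x,y)$. The ring $\bD(Y)[s]$, where $s$ is a central indeterminate, is noetherian. The space
$$
\cE=\bC[V][f\inv,s]\,f^s
$$
is a left $\bD(V)[s]$-module, with $\de_if^s=s(\de_if)f\inv f^s$. The shift
$$
t\big(a(x,s)f^s\big)=a(x,s+1)\,f\,f^s
$$
is a bijection of $\cE$. It commutes with $\bD(V)$ and satisfies $ts=(s+1)t$.

We make $\cN=\Hom_\bC(\bC[V],\cE)$ a right $\bD(Y)[s]$-module by setting
$$
A\cdot(P_xQ_y)={}^t\!P\circ A\circ Q\ ,\qquad\big(A\in\cN,\ P,Q\in\bD(V)\big)\ ,
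$$
where ${}^t\!P$ is the formal transpose. The shift $t$ acts on $\cN$ by composition. It is bijective, and both $t$ and $t\inv$ take submodules to submodules. The element we are interested in is
$$
\kappa=hf^sE\in\cN\ .
$$
Observe that $t\kappa=\kappa\cdot f(x)$.

\begin{proposition}\label{lattice}
There are a finitely generated $\bD(Y)[s]$-submodule $M$ of $\cN$ containing $\kappa$, and a nonzero polynomial $u_0$ whose roots are negative rational numbers, such that $u_0(s)M\subset tM$.
\end{proposition}

We first draw the conclusion, and prove Proposition \ref{lattice} afterwards.

\subsection{The polynomial $u$ and the division}

Let $M'=\kappa\cdot\bD(Y)[s]$. Then $tM'\subset M'$, so that
$$
M_\infty=\bigcup_{k\ge0}t^{-k}M'
$$
is an increasing union of submodules, and $tM_\infty=M_\infty$. The module $M''=M\cap M_\infty$ contains $\kappa$ and is finitely generated. Hence $t^kM''\subset M'$ for some $k$. Since $t$ is bijective,
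$$
u_0(s)M''\subset tM\cap tM_\infty=tM''\ .
$$
Applying $t^j$, we get $u_0(s+j)\,t^jM''\subset t^{j+1}M''$. Therefore the polynomial
$$
u(s)=\prod_{j=0}^ku_0(s+j)
$$
satisfies
$$
u(s)\kappa\in t^{k+1}M''\subset tM'=(t\kappa)\cdot\bD(Y)[s]\ .
$$
This is the identity \eqref{functional}, with $P_j(s)\in\bD(V)[s]$ and $Q_j\in\bD(V)$. All the roots of $u$ are negative.

We apply \eqref{functional} to $\ph\in R$, set $s=0$ and average over $K$. This gives
$$
u(0)\,h\ph=\sum_jEP_j(0)\big(fh\,EQ_j\ph\big)\ .
$$
For any $P\in\bD(V)$, the operator $EP$ coincides on $R$ with $\int_KkPk\inv\,dk\in\bD(V)^G$. Dividing by $u(0)$, we obtain \eqref{hadamard1}.

\subsection{Proof of Proposition \ref{lattice}}

We will obtain $M$ from a direct image under a compactification of the map $(g,x)\mapsto(x,gx)$.

Let $\overline G$ be a projective compactification of $G$, and consider the closure of $\{(g,x,gx)\}$ in $\overline G\times Y$. It contains the smooth affine variety
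$$
U=G\times\{x:f(x)\ne0\}
$$
as a dense open subset. By Hironaka's theorem, it has a projective resolution $W$, isomorphic over $U$, on which the pull-back $F$ of $f(x)$ has a zero divisor $\sum_ia_iZ_i$ with simple normal crossings. The projection $p:W\to Y$ is projective.

Every point of $W$ has a neighbourhood, in the ordinary topology, with bounded image in $Y$. By Lemma \ref{L2}, the rational form $\omega$ is then locally square integrable on $W$, and so it has no poles. Thus
\begin{equation}\label{regular}
\omega\in\Gamma(W,\Omega_W)\ ,
\end{equation}
where $\Omega_W$ is the sheaf of top-degree forms. This is the only use of the hypotheses on $\del$ and $h$.

\medskip

{\it The module on $W$.} The sheaf $\Omega_W$ is a right $\cD_W$-module, a vector field acting as minus the Lie derivative. Let
$$
\cK=(\Omega_WF^s)\cdot\cD_W[s]\ \subset\ \Omega_W[F\inv,s]F^s\ .
$$
The shift $t$ is an injective $\cD_W$-linear endomorphism of $\cK$, with image $(\Omega_WF^{s+1})\cdot\cD_W[s]$. We claim that $u_0(s)\cK\subset t\cK$ for
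$$
u_0(s)=\prod_i\prod_{j=1}^{a_i}(a_is+j)\ .
$$
In local coordinates $F=e\,z^a$, where $e$ is a unit and $z^a$ a monomial. Conjugation by $e^s$ preserves $\cD_W[s]$, so we can assume that $e=1$. The claim then follows from
$$
\big(z^{a(s+1)}dz\big)\cdot\de_z^a=\pm\prod_i\prod_{j=1}^{a_i}(a_is+j)\ z^{as}dz\ ,
$$
the product being over the $Z_i$ through the given point. Consequently, multiplication by $u_0(s)$ on $\cK$ factors as $t\circ c$, with $c$ a $\cD_W$-linear endomorphism.

\medskip

{\it Its direct image.} Let $\cD_{W\to Y}=p^*\cD_Y$ be the transfer module, and consider the hypercohomology group
$$
M_0=H^0\big(W,\ \cK\otimes^{L}_{\cD_W}\cD_{W\to Y}\big)\ .
$$
It is a right $\bD(Y)[s]$-module. By functoriality, $t$ and $c$ act on it, so that $u_0(s)M_0\subset tM_0$.

The module $M_0$ is finitely generated, by the usual argument for proper direct images. Indeed, $\cK$ is coherent over $\cD_W[s]$ and $W$ is quasi-projective. So $\cK$ has a left resolution by modules $\cF_i\otimes_{\cO_W}\cD_W[s]$, with $\cF_i$ locally free of finite rank. The corresponding spectral sequence starts from the modules
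$$
H^j(W,\cF_i)\otimes_{\bC[Y]}\bD(Y)[s]\ .
$$
These are finitely generated because $p$ is proper, and they vanish for $j>\dim W$. Only finitely many of them contribute to $M_0$.

By \eqref{regular}, $\omega F^s$ is a global section of $\cK$. It defines a morphism $\cD_W\to\cK$, hence a morphism $\cD_{W\to Y}\to\cK\otimes^L_{\cD_W}\cD_{W\to Y}$. We denote by $\kappa_0\in M_0$ the image of the section $1$.

\medskip

{\it The map to $\cN$.} Since $U$ is affine, restriction to $U$ maps $M_0$ to
$$
M_U=\Gamma(U,\cK)\otimes_{\bD(U)}\big(\bC[U]\otimes_{\bC[Y]}\bD(Y)\big)\ ,
$$
and $\kappa_0$ to $\omega f^s\otimes1$. If $w_i$ are linear coordinates on $Y$, then $M_U$ is the quotient of $\Gamma(U,\cK)\otimes_{\bC[Y]}\bD(Y)$ by the relations
\begin{equation}\label{relations}
(\eta\cdot\theta)\otimes Q=\sum_i\theta(w_i\circ p)\,\eta\otimes\de_{w_i}Q\ .
\end{equation}
Here it is enough to let $\theta$ run over generators of the $\bC[U]$-module of vector fields. We take the $\de_{x_i}$ and the right-invariant vector fields on $G$, all of which preserve $dg\wedge dx$.

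An element of $\Gamma(U,\cK)$ has the form $\eta=a\,dg\wedge dx$, with $a\in\bC[U][s]f^s$. We associate to it $A_a\in\cN$, given by
$$
A_a\psi(x)=\int_Ka(k,x)\,\psi(kx)\,dk\ .
$$
The assignment $\eta\otimes Q\mapsto A_a\cdot Q$ is balanced over $\bC[Y]$, and it respects \eqref{relations}. In fact, for $\theta=\de_{x_i}$ the required identity is the Leibniz rule under the integral sign. For $\theta$ right-invariant on $G$ it reads
$$
\int_K\theta\big(a(g,x)\psi(gx)\big)_{|_{g=k}}\,dk=0\ ,
$$
which holds because $\fg$ is the complexification of the Lie algebra of $K$.

We have thus defined a $\bD(Y)[s]$-linear map $M_0\to\cN$. It commutes with $t$ and sends $\kappa_0$ to $A_{hf^s}=\kappa$. Its image $M$ has the required properties. \qed

\section{$V$ self-dual: weights and slices}\label{sec_slices}

A point of $V$ is {\it stable} if its orbit is closed and its stabiliser is finite. The stable points form a Zariski open set. In this section and the next we assume that
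\begin{equation}\label{standing}
\text{$G$ is connected, $V\cong V^*$, and $V$ has a stable point.}
\end{equation}

Two classical tools will be used. The first is the theorem of Kempf and Ness \cite{KN}: if $\lan\xi x,x\ran=0$ for all $\xi\in\fg$, then $Gx$ is closed.

The second is Luna's slice theorem \cite{Lu}. If $Gx$ is closed, then $G_x$ is reductive, and the {\it slice} $N_x$ is a $G_x$-invariant complement of $\fg x$ in $V$. For $n\in N_x$ near $0$, the stabiliser of $x+n$ in $G$ is that of $n$ in $G_x$. Moreover, $G(x+n)$ is closed if and only if $G_xn$ is closed, and then the two slices are equivalent.

As a $G_x$-module,
\begin{equation}\label{slice}
V\cong N_x\oplus\fg/\fg_x\ .
\end{equation}
It follows that $(G_x^0,N_x)$ again satisfies \eqref{standing}. If $x\in V^b$, then $b$ is a real combination of cocharacters of $(T\cap G_x)^0$. By \eqref{slice}, the number $\del(b)$ is the same for $(G,V)$ and for $(G_x^0,N_x)$.

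We call $x$ {\it special} if $Gx$ is closed, $G_x^0\cong\SL_2$, and $N_x$ is the sum of $\bC^2\oplus\bC^2$ and a trivial $G_x^0$-module. These points are the complex counterpart of the $S^3$-strata of Schwarz \cite{S1}. The special points of $N_x$ form a cone. So, if there are any, then $x$ is a limit of special points of $V$.

\begin{proposition}\label{inequality}
Under the assumptions \eqref{standing}, $\del\ge0$ on $\fa$. If $\del(b)=0$ for some $b\ne0$, then $V$ contains a special point.
\end{proposition}

\begin{proof}
We use induction on $\dim G$. We may assume that the rank $r$ of $G$ is positive and, removing a trivial summand, that $V^G=0$.

The action has finite kernel, so the weights of $V$ span $\fa^*$. The kernels of the nonzero weights divide $\fa$ into pointed polyhedral cones. On each closed cone $\rho_V$ is linear and $\rho_\fg$ is subadditive, so that $\del(b_1+b_2)\ge\del(b_1)+\del(b_2)$. It is therefore enough to prove both statements for $b$ spanning an edge of one of the cones. For such $b$, the weights of $V^b$ span a space of dimension $r-1$.

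If some nonzero $x\in V^b$ has a closed orbit, then $\dim G_x<\dim G$, and both statements follow from the inductive hypothesis for $N_x$. From now on we assume that there is no such $x$.

We apply the Kempf--Ness theorem to sums of weight vectors, as in \cite{DK}. A vector of weight zero has a closed orbit, so $0$ is not a weight of $V$. Let $\nu$ be a weight of $V^b$. Then so is $-\nu$. Take any unit vectors $e$, $e'$ of weights $\nu$, $-\nu$, and set $x=e+e'$. We have $\lan\xi x,x\ran=0$ for $\xi$ in the Lie algebra of $T$, and for $\xi$ in any root space other than those of $\pm2\nu$. Since $Gx$ is not closed, $2\nu$ must be a root, and $\lan\xi_{2\nu}e',e\ran\ne0$ for a root vector $\xi_{2\nu}$. As $e$ was arbitrary, $\nu$ has multiplicity one.

A root which is twice an integral weight is a long root in a component of type $C_m$, $m\ge1$, where $C_1=A_1$ and $C_2=B_2$. Up to sign, these roots are mutually orthogonal. Hence
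$$
\dim V^b=2(r-1)\ ,
$$
and the components of type $C$ have total rank at least $r-1$.

If this total rank is $r-1$, then $\fg$ has a one-dimensional centre, which contains $b$. In this case $\rho_\fg(b)=0<\rho_V(b)$.

Otherwise $\fg$ is a sum of symplectic algebras, and $b$ annihilates all their long roots but one pair. After rescaling, $b$ is the coroot of a long root in a summand $\mathfrak{sp}_{2m}$. Then $\rho_\fg(b)=2m$. The eigenvalues of $b$ on $V$ are integers, symmetric about $0$, so that
$$
2\rho_V(b)\ge\dim V-2(r-1)\ .
$$
On the other hand, the existence of a stable point gives
$$
\dim V\ge\dim G+1\ge m(2m+1)+3(r-m)+1\ .
$$
Combining these estimates, we find
$$
2\del(b)\ge(2m-3)(m-1)+(r-m)\ge0\ .
$$
If $\del(b)=0$, then $r=m=1$, $\dim V=4$, and the eigenvalues of $b$ are $\pm1$. This means that $G=\SL_2$ and $V=\bC^2\oplus\bC^2$, so the origin is special.
\end{proof}

\begin{corollary}\label{vanishing}
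An invariant $h\in R$ which vanishes at all special points satisfies \eqref{admissible}.
\end{corollary}

\begin{proof}
Let $b\ne0$, $\del(b)=0$ and $x\in V^b$. Let $L$ be the centraliser of $b$ in $G$, and let $x'\in V^b$ be a vector of least norm in the closure of $Lx$. Then $\lan\xi x',x'\ran=0$ for $\xi$ in the Lie algebra of $L$. The same is true for the remaining root vectors, because they map $V^b$ to other eigenspaces of $b$. Thus $Gx'$ is closed.

By Proposition \ref{inequality} applied to $N_{x'}$, the point $x'$ is a limit of special points. Hence $h(x)=h(x')=0$.
\end{proof}

\section{$V$ self-dual: Taylor expansion at the special points}\label{sec_taylor}

\begin{proposition}\label{twist}
Under the assumptions \eqref{standing}, there is a nonzero homogeneous $h\in R$ such that
\begin{enumerate}
\item[\rm(i)] $h$ vanishes at all special points;
\item[\rm(ii)] $h\inv R$ is stable under $\bD(V)^G$.
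\end{enumerate}
\end{proposition}

If there are no special points we take $h=1$. The general case is treated in the next two subsections.

\subsection{Construction of $h$}

Let $x$ be special. Write $N_x=N_0\oplus\bC^4$, where $G_x^0=\SL_2$ acts trivially on $N_0$, and by left multiplication on $\bC^4$, the space of $2\times2$ matrices. We choose linear coordinates on $\bC^4$ in which the determinant is
$$
q(z)=z_1^2+z_2^2+z_3^2+z_4^2\ .
$$
Let $\fm$ be a complement of $\fg_x$ in $\fg$. The map
\begin{equation}\label{chart}
(\xi,n_0,z)\longmapsto\exp(\xi)(x+n_0+z)\ ,\qquad(\xi\in\fm,\ n_0\in N_0,\ z\in\bC^4)\ ,
\end{equation}
gives holomorphic coordinates near $x$. We set $y=(\xi,n_0)$. The $\SL_2$-invariant polynomials in $z$ are the polynomials in $q$. Hence, near $x$, every element of $R$ is a holomorphic function of $y$ and $q(z)$.

Let $S\subset V$ be the algebraic set of points with infinite stabiliser. In the coordinates \eqref{chart} it is given by $q(z)=0$, which is an irreducible germ. So exactly one irreducible component of $S$ passes through $x$, and it is a hypersurface.

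We let $h$ be a reduced equation for the union of the components of $S$ which contain special points. Then (i) holds and, in the coordinates \eqref{chart} at any special point,
\begin{equation}\label{localh}
h=(\text{unit})\cdot q(z)\ .
\end{equation}
The zero set of $h$ is stable under scalars and under $G$. So $h$ is homogeneous and transforms by a character $\chi$ of $G$.

To see that $\chi$ is trivial, we compose an equivalence $V\cong V^*$ with the hermitian product. This gives an antilinear bijection $j$ of $V$ commuting with $K$. Then $j(gx)=\sigma(g)j(x)$, where $\sigma$ is the antiholomorphic involution of $G$ fixing $K$. Therefore $j$ preserves $S$ and the set of special points, and the polynomial $\overline{h(jx)}$ is a multiple of $h$. It follows that $\chi=\bar\chi$ on $K$. Since $K$ is connected, $\chi=1$ and $h\in R$.

\subsection{The order of the pole}

It remains to prove (ii). We use the fact that the component of a smooth function along a spherical harmonic of degree $l$ vanishes to order $l$. This is the simplest case of the factorisation of equivariant functions in \cite[Lemma 4.2]{FRY}.

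Let $P\in\bD(V)^G$, $\ph\in R$ and $\Phi=P(\ph/h)$. Then $\Phi=\psi/h^m$ for some $m\ge1$ and $\psi\in R$. We must show that $h^{m-1}$ divides $\psi$.

We work in the coordinates \eqref{chart} at a special point. The function $1/q$ is harmonic on $\bR^4\setminus\{0\}$. By the Kelvin transform, each of its derivatives of order $l$ equals $H/q^{l+1}$, with $H$ a harmonic polynomial, homogeneous of degree $l$. By \eqref{localh} and the Leibniz rule, $\Phi$ is therefore a finite sum
\begin{equation}\label{kelvin}
\Phi(y,z)=\sum_ic_i(y,z)\,\frac{H_i(z)}{q(z)^{l_i+1}}\ ,
\end{equation}
with $c_i$ holomorphic and $H_i$ harmonic and homogeneous of degree $l_i$.

We average \eqref{kelvin} in $z$ over the sphere of radius $\varepsilon$ in $\bR^4$. The left-hand side is constant on this sphere. On the right-hand side, $H_i$ is orthogonal to the terms of degree less than $l_i$ in the Taylor expansion of $c_i$ at $z=0$. So the average of $c_iH_i$ is $O(\varepsilon^{2l_i})$, and
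$$
\Phi(y,z)=O\big(q(z)\inv\big)\ ,\qquad(z\in\bR^4,\ z\to0)\ .
$$
Since $\psi$ is a holomorphic function of $y$ and $q(z)$, its germ is divisible by $q^{m-1}$, hence by $h^{m-1}$.

By faithful flatness, $h^{m-1}$ also divides $\psi$ in the algebraic local ring of each special point. Every irreducible factor of $h$ vanishes at one of these points. Hence $h^{m-1}$ divides $\psi$ in $\bC[V]$, and the quotient is invariant. This proves Proposition \ref{twist}. \qed

\begin{rmk}\label{needh}
The factor $h$ cannot be omitted from \eqref{hadamard1}. For $\SL_2$ acting on $\bC^2\oplus\bC^2$ we have $R=\bC[q]$ and $h=q$. The image of $\bD(V)^G$ in $\bD(R)$ acts on the one-dimensional space $q\inv R/R$, where $q$ acts as zero. So \eqref{hadamard0} is impossible for $f=q$.
\end{rmk}

\section{Conclusion}\label{sec_conclusion}

We need a standard fact on finite groups, cf. \cite{Mo}, whose short proof we include.

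\begin{lemma}\label{finite}
Let $\Gamma$ be a finite group of automorphisms of a finitely generated domain $R_0$ over $\bC$. If $\bD(R_0)$ is simple, then so is $\bD(R_0^\Gamma)$.
\end{lemma}

\begin{proof}
In a nonzero ideal of the skew group ring $\bD(R_0)*\Gamma$, choose a nonzero element $\sum A_\gamma\gamma$ with as few terms as possible. Multiplying by an element of $\Gamma$ and using the simplicity of $\bD(R_0)$, we can assume that $A_1=1$. Its commutator with $\ph\in R_0$ has fewer terms, so $A_\gamma\gamma(\ph)=\ph A_\gamma$ for all $\gamma$ and $\ph$. Comparing principal symbols at the generic point, we get $A_\gamma=0$ for $\gamma\ne1$.

Thus the skew group ring is simple. So is $\bD(R_0)^\Gamma$, which is its corner at the averaging idempotent. This last ring maps to $\bD(R_0^\Gamma)$ by restriction. Hence every nonzero $f\in R_0^\Gamma$ generates the unit ideal of $\bD(R_0^\Gamma)$.
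\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (b), Proposition \ref{hadamard} applies with $h=1$ and gives \eqref{hadamard0} for every nonzero $f\in R$. A nonzero ideal of $\bD(R)$, or of the image of $\bD(V)^G$, contains such an $f$. Hence it contains $1$.

In case (a), Lemma \ref{finite} allows us to take $G$ connected. Let $H$ be a principal isotropy group, i.e., the stabiliser of a point on the closed orbit in a general fibre of $V\to V\quo G$, and set $G'=N_G(H)/H$. By the theorem of Luna and Richardson \cite{LR}, restriction is an isomorphism from $R$ onto $\bC[V^H]^{G'}$, and the reductive group $G'$ has a closed orbit with trivial stabiliser in $V^H$. The $G'$-module $V^H$ is again self-dual. Using Lemma \ref{finite} once more, we replace $(G,V)$ by $\big((G')^0,V^H\big)$. We may thus assume \eqref{standing}.

Take $h$ from Proposition \ref{twist}. By Proposition \ref{inequality} and Corollary \ref{vanishing}, the hypotheses of Proposition \ref{hadamard} are satisfied. Given a nonzero $f\in R$, the identity \eqref{hadamard1} between differential operators on $R$ extends to $R[h\inv]$, where it can be written as
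$$
1=\sum_jP_j\,f\,(hQ_jh\inv)\ .
$$
By Proposition \ref{twist} (ii), each $hQ_jh\inv$ preserves $R$, and so belongs to $\bD(R)$. Therefore $f$ generates the unit ideal, and $\bD(R)$ is simple.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cases}]
At lines 1 and 2 the representation is self-dual. At lines 3 and 4 the weights add up to zero, so that $2\rho_V(b)=\sum_\nu|\nu(b)|$, weights being counted with multiplicity. Let $b\ne0$.

For line 3, choose a root $\al$ with $|\al(b)|$ maximal, so that $2\rho_\fg(b)\le|\al(b)|\dim G$. Let $\mathfrak s\subset\fg_i$ be the corresponding copy of $\mathfrak{sl}_2$. Pairing each weight with its reflection in $\al$, we have
$$
\sum_\nu|\nu(b)|\ge\tfrac12|\al(b)|\sum_\nu|\nu(\al^\vee)|\ge\tfrac12|\al(b)|\codim V^{\mathfrak s}\ .
$$
The ideal $\fg_i$ is spanned by at most $\dim G$ conjugates of $\mathfrak s$. The hypothesis then gives $\codim V^{\mathfrak s}>2\dim G$, so $\del(b)>0$.

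For line 4, $R$ is a polynomial ring if $d\le2$ or $n=1$. Let $d\ge3$, $n\ge2$, and set $\Delta=\rho_\fg(b)=\sum_{i<j}|b_i-b_j|$. We must show that $\sum_\nu|\nu(b)|>2\Delta$. The monomials $e_i^d$ contribute at least $d\Delta/(n-1)$ to this sum. The pairs $e_i^{d-1}e_j$, $e_ie_j^{d-1}$ contribute at least $(d-2)\Delta$. This is enough unless $d=3$ and $n\ge4$.

In the remaining case we also compare $e_ie_ke_l$ with $e_je_ke_l$, for distinct $i,j,k,l$. Each square-free monomial lies in $3(n-3)$ such pairs, and each $\{i,j\}$ occurs $\binom{n-2}2$ times. So these monomials contribute at least $(n-2)\Delta/6$. Finally,
$$
\frac3{n-1}+\frac{n-2}6\ge\sqrt2-\frac16>1\ .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{varieties}]
Let $Z$ be an irreducible affine variety. Call $z\in Z$ {\it good} if, for every nonzero $f\in\bC[Z]$, the ideal of $\bD(Z)$ generated by $f$ contains a function not vanishing at $z$. By the Nullstellensatz, $\bD(Z)$ is simple if and only if all points are good.

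Let $Z'\to Z$ be an \'etale map of irreducible affine varieties, sending $z'$ to $z$. Then $\bD(Z')=\bC[Z']\otimes_{\bC[Z]}\bD(Z)$. If $J$ is an ideal of $\bD(Z)$, its elements of order at most $k$ form a module over the algebra of principal parts of order $k$. These algebras commute with \'etale base change on either side. So $\bC[Z']J=J\,\bC[Z']$, and this is the ideal of $\bD(Z')$ generated by $J$. By flatness, its intersection with $\bC[Z']$ is generated by $J\cap\bC[Z]$. Moreover, a nonzero function on $Z'$ is algebraic over $\bC[Z]$, and hence divides a nonzero element of $\bC[Z]$. It follows that $z'$ is good if and only if $z$ is good.

Now let $Gx\subset X$ be a closed orbit. The slice $N_x=T_xX/\fg x$ is self-dual under $G_x^0$, so all points of $N_x\quo G_x$ are good by Theorem \ref{main}. By \cite{Lu}, the image of $x$ in $X\quo G$ and the image of $0$ in $N_x\quo G_x$ have a common \'etale neighbourhood. Hence all points of $X\quo G$ are good.
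\end{proof}

\end{document}
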